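\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newcommand{\hs}{\mathcal{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle {#1},{#2}\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Projection Decompositions and Auerbach Bases]{Tight Frames, Projection Decompositions, and a Separable Banach Space with no Auerbach Basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an equivalent norm on the real or complex space $\ell_2$ for which no nonzero self-adjoint operator is a positive combination of contractive finite-rank projections. The norm is smooth, uniformly convex, and arbitrarily close to the Euclidean norm. The resulting space has no unit norm tight frame and no Auerbach basis. This answers in the negative the long-standing question of whether every separable Banach space has an Auerbach basis. In finite dimensions the situation is the opposite: Horn's theorem holds for every norm, so every $n$-dimensional normed space has unit norm tight frames of all lengths $k\ge n$. We also show that the unit sphere of every equivalent norm on a separable Hilbert space contains tight frames in the ordinary sense, and in infinite dimensions we determine the attainable frame bounds up to one endpoint.
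\end{abstract}

\maketitle

\section*{Introduction}

A sequence $\{x_j\}$ in a Hilbert space is a \textit{tight frame} with \textit{frame bound} $K>0$ if $\sum_j\ip{x}{x_j}x_j=Kx$ for all $x$. For unit vectors, this identity writes $KI$ as a sum of rank-one orthogonal projections. Dykema, Freeman, Kornelson, Larson, Ordower and Weber \cite{DFKLOW} asked which surfaces contain tight frames. They settled the case of ellipsoids by decomposing positive operators into sums of projections. Such decompositions, first studied by Fillmore \cite{Fi},are now well understood in Hilbert space \cite{KNZ}, as is much of the surrounding Schur--Horn theory \cite{BJ}.

For an ellipsoid, finding a tight frame and finding a projection decomposition are equivalent problems. For the unit sphere of a general norm they are different. One can ask for an ordinary tight frame lying on the sphere. One can also ask for a decomposition into projections which are contractive for the norm itself. We treat both questions, and the second turns out to contain a classical problem.

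Let $Z$ be a Banach space. Its contractive rank-one projections are the maps $z\mapsto f(z)x$ with $\|x\|=\|f\|=f(x)=1$. A sequence of such pairs $(x_j,f_j)$ is a \textit{unit norm tight frame} if $\sum_jf_j(z)x_j=Kz$ for some $K>0$ and all $z$. It is an \textit{Auerbach system} if $f_i(x_j)=0$ for $i\ne j$. An \textit{Auerbach basis} is an Auerbach system in which the $x_j$ have dense span and the $f_j$ separate points. No convergence of expansions is required.

By Auerbach's lemma, every finite-dimensional space has an Auerbach basis. Ch\'avez-Dom\'inguez, Freeman and Kornelson \cite{CFK} constructed unit norm tight frames of every length $k\ge\dim Z$ in complex spaces with a $1$-unconditional basis, and left the general finite-dimensional case open.

The question of whether every separable Banach space has an Auerbach basis goes back to the remarks in Banach's book \cite{Ba}; see \cite{Pe}, \cite{HMVZ} and \cite{HKR}. Day \cite{Day} found an infinite Auerbach system in every infinite-dimensional space. Ovsepian and Pe\l czy\'nski \cite{OP} showed that every separable space has a biorthogonal system with dense span, separating functionals, and $\sup_j\|x_j\|\|f_j\|<\infty$. Pe\l czy\'nski \cite{Pe} and Plichko \cite{Pl} lowered this supremum to $1+\E$, and Vershynin \cite{Ve} made the products tend to $1$. Nonseparable spaces without Auerbach bases are known \cite{GLT}, \cite{HKR}. We know of no earlier separable example. Our main result provides one which is almost isometric to Hilbert space.

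In what follows $\F$ is the real or complex field, $\hs$ is a separable Hilbert space over $\F$ with norm $\|\cdot\|$, and $x\otimes y$ is the operator $h\mapsto\ip{h}{y}x$. Adjoints and operator norms refer to the Hilbert space structure. If $N$ is another norm on $\hs$, an \textit{$N$-projection} is a nonzero idempotent $P$ with $N(Px)\le N(x)$ for all $x$.

\section{Theorems}

We prove three theorems. The first concerns finite dimensions, and its proof occupies Section \ref{finite}.

\begin{theorem}\label{horn}
Let $N$ be a norm on $\F^n$ and let $k\ge n$. Suppose that $\lambda_1\ge\dots\ge\lambda_n>0$ and $c_1\ge\dots\ge c_k\ge0$ satisfy
\[
\sum_{j=1}^rc_j\le\sum_{j=1}^r\lambda_j\quad(1\le r\le n),\qquad\sum_{j=1}^kc_j=\sum_{j=1}^n\lambda_j .
\]
Then there are rank-one $N$-projections $P_1,\dots,P_k$ such that $\sum_jc_jP_j$ is self-adjoint with eigenvalues $\lambda_1,\dots,\lambda_n$. In particular, every $n$-dimensional normed space has a unit norm tight frame of every length $k\ge n$.
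\end{theorem}

For the last assertion take $c_j=1$ and $\lambda_i=k/n$. The case $k=n$ of that assertion is Auerbach's lemma. When $N$ is the Euclidean norm, the theorem is equivalent to Horn's theorem \cite{Ho}. Its inequalities are necessary in that case, so they cannot be relaxed.

The second theorem is our main result, and is proved in Section \ref{infinite}. For the Euclidean norm in infinite dimensions, every positive operator of essential norm greater than $1$ is a sum of rank-one projections \cite{DFKLOW}. An arbitrarily small change of norm destroys all such decompositions, and the Auerbach bases with them.

\begin{theorem}\label{main}
Let $\hs$ have infinite dimension and let $\E>0$. There is a uniformly convex and uniformly smooth norm $N$ on $\hs$, of class $C^\infty$ away from $0$, with $\|x\|\le N(x)\le(1+\E)\|x\|$ for all $x$, which has the following properties.
\begin{enumerate}
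\item[(a)] Let $c_j>0$, and let $P_j$ be $N$-projections of finite rank. If $\sum_jc_jP_j$ is a nonempty finite sum, or a series converging in the weak operator topology, then its sum is not self-adjoint.
\item[(b)] No Auerbach system in $(\hs,N)$ has dense linear span.
\end{enumerate}
Thus the separable Banach space $(\hs,N)$ has neither a unit norm tight frame nor an Auerbach basis.
\end{theorem}

So $\E$ cannot be removed from the theorem of Pe\l czy\'nski and Plichko, even for spaces isomorphic to $\ell_2$. A separate argument (Proposition \ref{czero}) gives a norm with property (b) on every separable real space containing $c_0$.

The third theorem, proved in Section \ref{surfaces}, returns to ordinary tight frames. Call $N:\hs\to[0,\infty)$ a \textit{gauge} if it is Lipschitz, positively homogeneous, and bounded below by a positive multiple of $\|x\|$. Every equivalent norm is a gauge. Put $\Sigma_N=\{x:N(x)=1\}$. When $\dim\hs=\infty$, put
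\[
N_{ess}=\sup\Big\{\limsup_{n}N(w_n)\;:\;\|w_n\|=1,\ w_n\to0\text{ weakly}\Big\}.
\]

\begin{theorem}\label{surf}
Let $N$ be a gauge on $\hs$. If $\dim\hs=n$ is finite, then $\Sigma_N$ contains a tight frame of every length $k\ge n$. If $\dim\hs=\infty$, then $\Sigma_N$ contains a tight frame with frame bound $K$ whenever $K>N_{ess}^{-2}$, and contains none when $K<N_{ess}^{-2}$.
\end{theorem}

For $N(x)=\|T^{-1}x\|$ with $T$ positive and invertible, we have $N_{ess}^2=\|T^{-2}\|_{ess}$. This recovers the existence theorem for ellipsoidal tight frames in \cite{DFKLOW}.

\section{A Construction in $\F^n$}\label{finite}

Auerbach's lemma is proved by maximizing a determinant. We maximize instead the infimum of a convex function built from determinants. Functions of this kind appear in the work of Barthe \cite{Bar} and Forster \cite{Fo}, and, with weighted principal minors, in that of Franks \cite{Fr}.

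The case $n=1$ is trivial, so let $n\ge2$. Let $\Pi$ be the convex hull of the permutations of $(\lambda_1,\dots,\lambda_n,0,\dots,0)\in\R^k$. The inequalities in Theorem \ref{horn} say exactly that $c\in\Pi$. The rank-one $N$-projections form a compact set, so it suffices to treat a dense set of pairs $(\lambda,c)$ with $c\in\Pi$. We may therefore assume that $\mu_r:=\lambda_r-\lambda_{r+1}>0$ for $1\le r\le n$, where $\lambda_{n+1}=0$.

For nonempty families $\mathcal B_r$ of $r$-element subsets of $\{1,\dots,k\}$, consider the polytope
\begin{equation}\label{poly}
Q=\sum_{r=1}^n\mu_r\conv\{\mathbf 1_I:I\in\mathcal B_r\}.
\end{equation}
There are finitely many such polytopes, and they all lie in the hyperplane $L$ on which the coordinates sum to $\sum\lambda_i$. If every $\mathcal B_r$ contains all $r$-element subsets, comparison of support functions gives $Q=\Pi$. Since $\Pi$ has interior in $L$, we may also assume that $c$ lies on the boundary in $L$ of none of these polytopes. In particular, every $c_j$ is positive.

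For $y=(y_1,\dots,y_k)\in(\F^n)^k$ and $t\in\R^k$, let $M=\sum_je^{t_j}y_j\otimes y_j$, and let $M_r$ be its upper left $r\times r$ corner. Define
\[
\Phi(y,t)=\sum_{r=1}^n\mu_r\log\det M_r-\sum_{j=1}^kc_jt_j,\qquad\phi(y)=\inf_t\Phi(y,t).
\]
The function $\phi$ is upper semicontinuous, with values in $[-\infty,\infty)$. Translating $t$ shows that
\begin{equation}\label{scale}
\phi(a_1y_1,\dots,a_ky_k)=\phi(y)+2\sum_jc_j\log a_j\qquad(a_j>0).
\end{equation}

\begin{lemma}\label{envelope}
The function $\phi$ is finite at some point. If $\phi(y)$ is finite, then the infimum is attained at some $t$, and $\phi$ is differentiable at $y$. With $W=\sum_r\mu_r(M_r^{-1}\oplus0)$, we have
\[
e^{t_j}\ip{y_j}{Wy_j}=c_j,\qquad D\phi(y)h=2\re\sum_je^{t_j}\ip{h_j}{Wy_j}.
\]
\end{lemma}

\begin{proof}
For $|I|=r$, let $\Delta_I$ be the determinant formed by the first $r$ coordinates of the vectors $y_j$, $j\in I$. Let $\mathcal B_r$ consist of those $I$ with $\Delta_I\ne0$. By the Cauchy--Binet formula,
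\[
\det M_r=\sum_{I\in\mathcal B_r}|\Delta_I|^2e^{\ip{t}{\mathbf 1_I}}.
\]
If some $\mathcal B_r$ is empty, then $\phi(y)=-\infty$. Otherwise $\Phi(y,t)$ differs by a bounded function of $t$ from $\max_{q\in Q}\ip{t}{q-c}$, with $Q$ as in \eqref{poly}. Hence $\phi(y)$ is finite exactly when $c\in Q$. This holds when all the $\Delta_I$ are nonzero.

Suppose $\phi(y)$ is finite, so that $c$ is interior to $Q$ in $L$. Adding a constant vector to $t$ does not change $\Phi$, so we restrict to $\sum t_j=0$. On this subspace $\Phi(y,t)\to\infty$ as $\|t\|\to\infty$, and the minimum is attained.

The second derivative of $\log\det M_r$ in a direction $v\in\R^k$ is the variance of $\ip{v}{\mathbf 1_I}$ under a probability distribution with support $\mathcal B_r$. If all these variances vanish, then $\ip{v}{\cdot}$ is constant on $Q$, so $v$ is a constant vector. Thus $\Phi(y,\cdot)$ is convex, with positive definite Hessian on our subspace. By the implicit function theorem, the minimizer depends smoothly on $y$ near the given point. The two formulas follow by differentiating $\Phi$ in $t$ and in $y$.
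\end{proof}

\begin{proof}[Proof of Theorem \ref{horn}]
Maximize $\phi(Ux_1,\dots,Ux_k)$ over the compact set on which $U$ is unitary (orthogonal if $\F=\R$) and $N(x_j)=1$ for all $j$. The maximum is finite by Lemma \ref{envelope} and \eqref{scale}. Fix a maximizer, put $y_j=Ux_j$, and take $t$, $M$ and $W$ from the lemma. Set
\[
f_j=c_j^{-1}e^{t_j}U^*Wy_j,\qquad P_j=x_j\otimes f_j .
\]
Then $\ip{x_j}{f_j}=1$, so $P_j$ is a rank-one idempotent.

Replace one $x_j$ by $x_j+sh$, where $s>0$ is small. By maximality and \eqref{scale}, the value of $\phi$ increases by at most $2c_j\log N(x_j+sh)\le2c_jsN(h)$. Letting $s\to0$ gives $\re\ip{h}{f_j}\le N(h)$ for every $h$. Hence $P_j$ is an $N$-projection.

We have $\sum_jc_jP_j=U^*MWU$. Each $M(M_r^{-1}\oplus0)$ is lower triangular, with $r$ ones followed by zeros on its diagonal. So $MW$ is lower triangular with diagonal $\lambda_1,\dots,\lambda_n$. Finally, replace $U$ by $e^{sS}U$, where $S^*=-S$. Maximality gives
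\[
0=\re\sum_je^{t_j}\ip{Sy_j}{Wy_j}=\re\trace(SMW).
\]
Since this holds for every such $S$, the matrix $MW$ is self-adjoint.
\end{proof}

\section{A Norm with no Projection Decompositions}\label{infinite}

The proof just given obtained self-adjointness from stationarity under rotations. To prevent self-adjointness, we look for a norm which strictly increases along one fixed motion that preserves $\|\cdot\|$. The motion will be translation to the right in $L^2(0,1)$. Translation does not map this space into itself, but the test functions defining the norm vanish near the endpoints, and so no boundary terms appear. The resulting identity is of virial type, as in the theory of positive commutators \cite{Pu}.

We may take $\hs=L^2(0,1)$ and $\E\le1/4$. Let $(Bx)(s)=sx(s)$. For $x\ne0$, let
\[
b(x)=\frac{\ip{Bx}{x}}{\|x\|^2}\in(0,1)
\]
be the center of mass of $|x|^2$. Choose a sequence of pairs $(a_m,\ph_m)$, $m\ge1$, in which $a_m\in(0,1)$ is rational and $\ph_m$ is a real $C^\infty$ function on $\R$ with compact support in $(0,a_m)$. We require that for each rational $a\in(0,1)$, the functions $\ph_m$ with $a_m=a$ span a dense subspace of $L^2(0,a)$. Put
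\[
\ph_{m,b}(s)=\ph_m(b-s),\qquad
\chi_m(b)=\begin{cases}e^{-1/(b-a_m)}&\text{if }b>a_m,\\0&\text{if }b\le a_m.\end{cases}
\]
Both $\chi_m$ and $\chi_m'$ take values in $[0,1]$, and both are positive exactly when $b>a_m$. If $a_m<b<1$, then $\ph_{m,b}$ has compact support in $(0,1)$. We write $\ph'_{m,b}$ for its derivative in $s$, so that $\partial_b\ph_{m,b}=-\ph'_{m,b}$. Define $\psi_m(0)=0$ and
\[
\psi_m(x)=\chi_m(b(x))\,|\ip{x}{\ph_{m,b(x)}}|^2\qquad(x\ne0).
\]
Then $\psi_m(\alpha x)=|\alpha|^2\psi_m(x)$ for $\alpha\in\F$. As a function on a real Hilbert space, $\psi_m$ is $C^\infty$ away from $0$, and each of its derivatives is bounded on the unit sphere.

We use the Fourier transform $\widehat x(\xi)=\ip{x}{e_\xi}$, where $e_\xi(s)=e^{i\xi s}$ and $\xi\in\R$. Each $e_\xi$ is a unit vector of complex $L^2(0,1)$. When $\F=\R$, operators are extended to the complex space in the usual way. Recall that $\int\widehat x\,\overline{\widehat y}\dd\xi=2\pi\ip{x}{y}$. Let
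\[
w(\xi)=(1+|\xi|)^{-3},\qquad p(x)=\Big(\int_\R|\widehat x(\xi)|^2w(\xi)\dd\xi\Big)^{1/2}.
\]
Since $\int w=1$, we have $p(x)\le\|x\|$. If $a_m<b<1$, then $|\widehat{\ph_{m,b}}|$ is independent of $b$ and decreases rapidly. So there are constants $C_m$ such that, for these $b$,
\begin{equation}\label{test}
(1+|\xi|)\,|\widehat{\ph_{m,b}}(\xi)|\le C_mw(\xi),\qquad
|\ip{x}{\ph_{m,b}}|,\ |\ip{x}{\ph'_{m,b}}|\le C_mp(x).
\end{equation}
The second pair of bounds follows from the first by Plancherel's theorem and the Cauchy--Schwarz inequality.

Choose $r_m>0$ so small that $3\sum_mr_mC_m^2\le\E$, and that the derivatives of $r_m\psi_m$ of orders $0,1,\dots,m+1$ have norm at most $\E2^{-m}$ on the unit sphere. Our norm is defined by
\begin{equation}\label{norm}
N(x)^2=\|x\|^2+\sum_{m=1}^\infty r_m\psi_m(x).
\end{equation}
To describe its derivative, let $x\ne0$ and $b=b(x)$, and set
\begin{align*}
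u(x)&=\sum_mr_m\chi_m(b)\,\ip{x}{\ph_{m,b}}\,\ph_{m,b},\\
\theta(x)&=\sum_mr_m\chi'_m(b)\,|\ip{x}{\ph_{m,b}}|^2,\\
\tau(x)&=\sum_mr_m\chi_m(b)\re\big(\ip{x}{\ph_{m,b}}\ip{\ph'_{m,b}}{x}\big),\\
\kappa(x)&=\|x\|^{-2}\big(\theta(x)-2\tau(x)\big).
\end{align*}
Only indices with $a_m<b$ contribute to these sums. Therefore \eqref{test} gives
\begin{equation}\label{small}
|\widehat{u(x)}(\xi)|\le\E\,p(x)\,w(\xi),\qquad|\kappa(x)|\,\|x\|^2\le\E\,p(x)^2.
\end{equation}
Finally, put
\begin{equation}\label{dual}
J(x)=x+u(x)+\kappa(x)\big(B-b(x)I\big)x .
\end{equation}
Note that $J(\alpha x)=\alpha J(x)$ for $\alpha>0$.

\begin{lemma}\label{isnorm}
The function $N$ is a uniformly convex and uniformly smooth norm, of class $C^\infty$ away from $0$, and $\|x\|\le N(x)\le(1+\E)\|x\|$. If $N(x)=1$, then the only functional $f$ of dual norm $1$ with $f(x)=1$ is $f=\ip{\cdot}{J(x)}$.
\end{lemma}

\begin{proof}
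By homogeneity and the choice of $r_m$, the series in \eqref{norm} and all its derivatives converge locally uniformly away from $0$. Its sum lies between $0$ and $\E\|x\|^2$, and its second derivative has norm at most $\E$ at every $x\ne0$. Integrating along segments which miss $0$, and then using continuity, we obtain
\[
(2-\E)\|h\|^2\le N(x+h)^2+N(x-h)^2-2N(x)^2\le(2+\E)\|h\|^2
\]
for all $x$ and $h$. Thus $\{N\le1\}$ is convex. Since $N(\alpha x)=|\alpha|N(x)$, it follows that $N$ is a norm. The two inequalities also give uniform convexity and uniform smoothness.

We have $Db(x)h=2\|x\|^{-2}\re\ip{h}{(B-b(x)I)x}$. With $x$ held fixed, the derivative of $\sum_mr_m\chi_m(b)|\ip{x}{\ph_{m,b}}|^2$ in $b$, at $b=b(x)$, is $\theta(x)-2\tau(x)$. The chain rule now gives
\[
D(N^2)(x)h=2\re\ip{h}{J(x)}.
\]
If $N(x)=1$ and $f$ is as in the statement, then $N-\re f$ has a minimum at $x$. Hence $\re f=DN(x)=\re\ip{\cdot}{J(x)}$, and this determines $f$.
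\end{proof}

The next lemma expresses the growth of $N$ under translation.

\begin{lemma}\label{virial}
For $x\ne0$, let $F_x=\kappa(x)|\widehat x|^2$ and $G_x=2\im\big(\widehat{u(x)}\,\overline{\widehat x}\big)$. Then
\begin{gather}
2\im\big(\widehat{J(x)}\,\overline{\widehat x}\big)=F_x'+G_x,\label{vone}\\
\int_\R\big(F_x(\xi)-\xi G_x(\xi)\big)\dd\xi=2\pi\theta(x)>0.\label{vtwo}
\end{gather}
\end{lemma}

\begin{proof}
The real multiples of $x$ in \eqref{dual} contribute nothing to the left side of \eqref{vone}. Since $\widehat{Bx}=i\,\widehat x\,'$, we have $2\im(\widehat{Bx}\,\overline{\widehat x})=(|\widehat x|^2)'$. This proves \eqref{vone}.

By Plancherel's theorem, $\int F_x=2\pi(\theta(x)-2\tau(x))$. Let $b=b(x)$. Every $\ph_{m,b}$ occurring in $u(x)$ has compact support in $(0,1)$, so $\xi\,\widehat{\ph_{m,b}}=-i\,\widehat{\ph'_{m,b}}$. Integrating term by term, as \eqref{test} allows, gives
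\[
\int_\R\xi G_x(\xi)\dd\xi=2\sum_mr_m\chi_m(b)\im\big(-2\pi i\,\ip{x}{\ph_{m,b}}\ip{\ph'_{m,b}}{x}\big)=-4\pi\tau(x).
\]
This proves the equality in \eqref{vtwo}.

Suppose that $\theta(x)=0$. Then $x$ is orthogonal to $\ph_{m,b}$ whenever $a_m<b$. By the density requirement, $x$ vanishes almost everywhere on $(b-a,b)$ for each rational $a\in(0,b)$, and hence on $(0,b)$. But then the center of mass of $|x|^2$ is strictly greater than $b$, which is absurd.
\end{proof}

We need an a priori bound in order to sum these identities. Recall that $\{y_j\}$ is a \textit{Bessel sequence} with bound $\beta$ if $\sum_j|\ip{h}{y_j}|^2\le\beta\|h\|^2$ for all $h$. In that case
\begin{equation}\label{trace}
\sum_j|\widehat{y_j}(\xi)|^2\le\beta\quad\text{for all }\xi,\qquad\sum_jp(y_j)^2\le\beta .
\end{equation}
The first inequality is the case $h=e_\xi$, and the second follows by integrating against $w$.

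\begin{lemma}\label{bessel}
Let $y_1,\dots,y_n\in\hs$ be nonzero. Let $X,Y:\F^n\to\hs$ send the $j$-th coordinate vector to $y_j$ and to $J(y_j)$, respectively. Then
\[
\|Y-X\|\le\tfrac12\|X\|,\qquad\|X\|^2\le2\min\big(\|XY^*\|,\|Y^*X\|\big).
\]
\end{lemma}

\begin{proof}
We have $\|B-b(x)I\|\le1$ and $p(x)\le\|x\|$. So \eqref{small} and \eqref{dual} give $\|J(x)-x\|\le2\E p(x)\le\frac12p(x)$. By \eqref{trace} with $\beta=\|X\|^2$,
\[
\|Y-X\|^2\le\sum_j\|J(y_j)-y_j\|^2\le\tfrac14\|X\|^2.
\]
Consequently $\|X\|^2=\|XX^*\|\le\|XY^*\|+\frac12\|X\|^2$. The same argument applies to $X^*X$.
\end{proof}

\begin{proposition}\label{notsa}
Let $\{y_j\}$ be a nonempty finite or infinite Bessel sequence of nonzero vectors. Then $A=\sum_jy_j\otimes J(y_j)$ converges strongly, and $A$ is not self-adjoint.
\end{proposition}

\begin{proof}
By Lemma \ref{bessel}, $\{J(y_j)\}$ is also a Bessel sequence, so the series converges strongly. Let $\beta$ be a Bessel bound for $\{y_j\}$, and put
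\[
F=\sum_jF_{y_j},\qquad G=\sum_jG_{y_j}.
\]
By \eqref{small} and \eqref{trace}, we have $\sum_j|\kappa(y_j)|\,\|y_j\|^2\le\E\beta$. Both $|\widehat y|$ and $|\widehat y\,'|$ are bounded by $\|y\|$. Hence the series for $F$ and its termwise derivative converge uniformly, and $F$ is $C^1$. The series for $F$ also converges absolutely in $L^1(\R)$. Next,
\[
\sum_j|G_{y_j}(\xi)|\le2\E w(\xi)\sum_jp(y_j)\,|\widehat{y_j}(\xi)|\le2\E\beta w(\xi).
\]
Since $|\xi|w(\xi)$ is integrable, the series for $\xi G$ converges absolutely in $L^1(\R)$ as well. We may therefore sum \eqref{vtwo}, which gives
\begin{equation}\label{positive}
\int_\R(F-\xi G)\dd\xi=2\pi\sum_j\theta(y_j)>0.
\end{equation}

Suppose that $A$ is self-adjoint. Then
\[
\ip{e_\xi}{Ae_\xi}=\sum_j\widehat{J(y_j)}(\xi)\,\overline{\widehat{y_j}(\xi)}
\]
is real for every $\xi$. By \eqref{vone}, $F'+G=0$, and so $(\xi F)'=F-\xi G$. This derivative is integrable, so $\xi F(\xi)$ has finite limits at $\pm\infty$. Both limits are zero, because $F$ is integrable. Hence the integral in \eqref{positive} vanishes, a contradiction.
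\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The regularity of $N$ was established in Lemma \ref{isnorm}.

For (a), let $A=\sum_jc_jP_j$. By Auerbach's lemma, the identity on the range of $P_j$ is a finite sum of contractive rank-one projections. Composing these with $P_j$ writes $P_j$ as a finite sum of rank-one $N$-projections. By Lemma \ref{isnorm}, each of them has the form $x\otimes J(x)$ with $N(x)=1$. Since $J$ is homogeneous, $c_jP_j$ is a finite sum of operators $y\otimes J(y)$ with $y\ne0$. List all these vectors in order as $\{y_i\}$.

The partial sums of $\sum_jc_jP_j$ are bounded in norm, by the uniform boundedness principle. Each of them is the operator $XY^*$ of Lemma \ref{bessel} for an initial segment of $\{y_i\}$. Hence $\{y_i\}$ is a Bessel sequence, and $A=\sum_iy_i\otimes J(y_i)$. By Proposition \ref{notsa}, $A$ is not self-adjoint.

For (b), suppose that $(x_j,f_j)$ is an Auerbach system with dense span. It is countable, since $N(x_i-x_j)\ge1$ for $i\ne j$. By Lemma \ref{isnorm}, $f_j=\ip{\cdot}{J(x_j)}$. For every finite subfamily, biorthogonality says that $Y^*X=I$. So Lemma \ref{bessel} shows that $\{x_j\}$ is a Bessel sequence with bound $2$. The bounded operator $A=\sum_jx_j\otimes J(x_j)$ fixes every $x_j$, and therefore $A=I$. This contradicts Proposition \ref{notsa}.
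\end{proof}

In the presence of $c_0$, a norm with corners gives a shorter proof of (b).

\begin{proposition}\label{czero}
Let $Z$ be a separable real Banach space containing an isomorphic copy of $c_0$. Then $Z$ has an equivalent norm in which no Auerbach system has dense span.
\end{proposition}

\begin{proof}
By Sobczyk's theorem \cite{So}, every copy of $c_0$ in a separable space is complemented. So we may write $Z=c_0\oplus V$. Let $\delta_0,\delta_1,\dots$ be the unit vectors of $c_0$. For $x=(x_0,x_1,\dots)\in c_0$, put $g(x)=\sum_{n\ge1}2^{-n}x_n$. Give $Z$ the equivalent norm
\[
N(x,v)=\|v\|+|x_0|+\max_{0\le t\le1}\big[(1-t^2)\|x\|_\infty+|tx_0+t^2g(x)|\big].
\]
Suppose $x_0>0$. Taking $t$ small shows that the maximum exceeds $\|x\|_\infty$. Since $|g(x)|\le\|x\|_\infty$, the maximum is attained only at points with $t>0$, and the absolute value inside it can be dropped. Thus a small decrease in $x_0$ lowers $N$ by at least the same amount. A small decrease in $x_n$ lowers $N$ strictly whenever $n\ge1$ and $|x_n|<\|x\|_\infty$. It follows that every norming functional $f$ of $(x,v)$ satisfies
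\begin{equation}\label{corner}
f(\delta_0)\ge1,\qquad f(\delta_n)>0\quad\text{for all large }n.
\end{equation}

Let $(z_j,f_j)$ be an Auerbach system with dense span, and let $\ell(x,v)=x_0$. After changing signs, we may assume $\ell(z_j)\ge0$ for all $j$. The $f_j$ are bounded and tend to zero on a dense subspace, so $f_j(\delta_0)\to0$. By \eqref{corner}, the set $S=\{j:\ell(z_j)>0\}$ is finite. It is nonempty, since $\ell\ne0$. The functionals $\ell$ and $\sum_{j\in S}\ell(z_j)f_j$ agree on every $z_i$, so they are equal. At $\delta_n$ with $n$ large, the first vanishes and the second is positive, a contradiction.
\end{proof}

\section{Tight Frames on Surfaces}\label{surfaces}

In finite dimensions we use the theorem of Yamabe and Yujob\^o \cite{YY}: every continuous real function on the unit sphere of $\R^k$ is constant on some orthonormal basis. We combine it with the passage from $\R^k$ to $\R^n$ which is used for ellipsoids in \cite{DFKLOW}. In infinite dimensions we remove a fixed fraction of one diagonal entry at each step. This is in the spirit of the inductive constructions of diagonals in \cite{MT}.

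\begin{proof}[Proof of Theorem \ref{surf}]
Suppose first that $\hs=\F^n$. Let $P:\R^k\to\R^n\subset\F^n$ be the coordinate projection. There is an orthonormal basis $v_1,\dots,v_k$ of $\R^k$ on which $v\mapsto N(Pv)$ takes a constant value $c$. The vectors $Pv_j$ satisfy $\sum_jPv_j\otimes Pv_j=I$, so $c>0$. Hence $\{c^{-1}Pv_j\}$ is a tight frame in $\Sigma_N$.

Now let $\dim\hs=\infty$, and let $L$ be a Lipschitz constant for $N$. A tight frame $\{x_j\}\subset\Sigma_N$ with frame bound $K$ is infinite and weakly null, and it satisfies $L^{-1}\le\|x_j\|\le\sqrt K$. The unit vectors $x_j/\|x_j\|$ then show that $N_{ess}\ge K^{-1/2}$.

Conversely, let $K>N_{ess}^{-2}$. Replacing $N$ by $\sqrt KN$, we may assume that $K=1$ and $N_{ess}>1$. Fix $\gamma\in(1,N_{ess})$, and put $\delta=(\gamma-1)/(2L)\in(0,1)$. Every closed subspace of finite codimension contains a unit vector $z$ with $N(z)\ge\gamma$. To find one, project a suitable weakly null sequence onto the subspace and normalize.

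Suppose that $x_1,\dots,x_m\in\Sigma_N$ have been chosen, with $R=I-\sum_{j\le m}x_j\otimes x_j\ge0$, and let $e\in\hs$. Choose a unit vector $v$ with $\ip{v}{R^{1/2}e}=\|R^{1/2}e\|$. Choose a unit vector $z$ orthogonal to $v,e,x_1,\dots,x_m$, with $N(z)\ge\gamma$. Then $R^{1/2}z=z$. The vector
\[
y=R^{1/2}\big(\delta v+\sqrt{1-\delta^2}\,z\big)
\]
is the image of a unit vector under $R^{1/2}$, so $y\otimes y\le R$. Also $\|y\|\le1$ and $\|y-z\|\le2\delta$, which give $1\le N(y)\le L$. Put $x_{m+1}=y/N(y)\in\Sigma_N$. The new remainder $R'=R-x_{m+1}\otimes x_{m+1}$ is positive. Since $\ip{y}{e}=\delta\|R^{1/2}e\|$, it satisfies
\[
\ip{R'e}{e}\le(1-\delta^2L^{-2})\ip{Re}{e}.
\]

Start with $R=I$, and let $e$ run through an orthonormal basis, visiting each member infinitely often. The remainders decrease strongly to a positive operator with zero diagonal, which must be $0$. Thus $\sum_jx_j\otimes x_j=I$.
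\end{proof}

\begin{remark}
The endpoint $K=N_{ess}^{-2}$ may or may not be attained. It is attained for the Euclidean sphere. It is not attained when $N(x)^2=\ip{(I-C)x}{x}$ for a nonzero compact $C$ with $0\le C\le\frac12I$. Indeed, a tight frame with bound $1$ on that surface would consist of unit vectors in $\ker C$.
\end{remark}

\begin{remark}
For the norm \eqref{norm} we have $N(x)^2\le\|x\|^2+\E p(x)^2$, and $p$ tends to zero along weakly null sequences. So $N_{ess}=1$. The unit sphere of this norm therefore contains ordinary tight frames with every bound $K>1$, although the space has no unit norm tight frame of its own. We do not know whether every infinite-dimensional separable Banach space can be renormed so as to have no Auerbach basis.
\end{remark}

\end{document}
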